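\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Singularities and pseudo-Anosov dilatations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\maketitle

\begin{abstract}
We study how the singularities of a pseudo-Anosov homeomorphism of a closed surface of genus $g$ constrain its dilatation. Without any constraint, the least entropy has order $1/g$, by a theorem of Penner. We prove that for homeomorphisms with a single singularity it has order $(\log g)/g$. We then determine the least entropy in every stratum up to a power of $\log g$: it is $d/g$, where $d$ is the number of distinct orders of singularities. This holds for orientable and for nonorientable foliations, and in every non-hyperelliptic component of a stratum of abelian differentials. Up to logarithmic factors, this solves a problem of Farb.
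\end{abstract}

\section{Introduction}

Let $f$ be a pseudo-Anosov homeomorphism of the closed orientable surface of genus $g\geq 2$, and let $\lambda(f)$ be its dilatation. The invariant foliations of $f$ have finitely many singularities, with $p_1,\dots,p_r\geq3$ prongs, where $\sum(p_i-2)=4g-4$. The list of the $p_i$, together with the orientability or nonorientability of the foliations, is the \emph{stratum} of $f$. Masur--Smillie \cite{MS} showed that every nonempty stratum of quadratic differentials occurs in this way. For a stratum $\cS$, or a connected component of one, set
\[ L(\cS)=\min\{\log\lambda(f): f \mbox{ belongs to } \cS\}. \]

Penner \cite{Pe} proved that the minimum of $L(\cS)$ over all strata of genus $g$ is comparable to $1/g$. Farb \cite[Problem 7.5]{Fa} asked for upper and lower bounds in each stratum separately, and Boissy--Lanneau \cite{BL1} refined the problem to connected components.

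\paragraph{Minimal strata.}
Farb--Leininger--Margalit \cite{FLM} showed that an algebraic condition, such as acting trivially on homology, can force a dilatation to be large. Our first result is that having only one singularity is a condition of this kind.

\begin{theorem}\label{thm:minimal}
If a pseudo-Anosov homeomorphism $f$ of genus $g\geq2$ has exactly one singularity, then
\[ \log\lambda(f)\geq \frac{\log g}{80\,g}. \]
For each $g\geq 2$ there is such an $f$ with orientable foliations and $\log\lambda(f)<\log(g+2)/g$.
\end{theorem}

One step of the lower bound draws on an idea of \cite{FLM}. There one works in the flat metric of $f$, shows that a short curve can hardly cross its image if $\lambda(f)$ is small, and plays this against the action on homology. We consider saddle connections that are short compared to a neighboring empty rectangle. These stay disjoint from their images for many iterates, so they fall into few orbits. We combine this with a determinant estimate and an invariant of saddle connections with values in $\Z/(4g-2)\Z$.

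\paragraph{Arbitrary strata.}
Let $d(\cS)$ denote the number of distinct values among the $p_i$.

\begin{theorem}\label{thm:strata}
There is a constant $C$ with the following property. Let $\cS$ be a nonempty stratum of genus $g\geq2$, orientable or not, or a non-hyperelliptic component of an orientable stratum. Then
\[ \frac{d(\cS)}{57\,g}\leq L(\cS)\leq C\,\frac{d(\cS)}{g}\,(\log g)^{15}. \]
\end{theorem}

The lower bound is a quick consequence of known volume estimates. The content of the theorem is that it is sharp up to a logarithmic factor, which by Theorem~\ref{thm:minimal} cannot be removed entirely. We always have $d(\cS)\leq\sqrt{8g}$, and some strata have $d(\cS)\geq\lfloor\sqrt g\rfloor$. Thus the largest value of $L(\cS)$ over the strata of genus $g$ is $g^{-1/2+o(1)}$.

The examples start from Thurston's product of two multitwists, as do those of \cite{FLM}. We pass to another cross section of its suspension flow, specified by integer labels on the squares of a square-tiled surface. The labels behave like the angles of a tiling by rhombi, and the singularities of the new map can be read off from the cone angles.

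We have not tried to optimize the exponent $15$, and we do not separate the components of nonorientable strata.

\begin{question}
Is $L(\cS)\leq C\,d(\cS)(\log g)/g$ for all $\cS$ as in Theorem~\ref{thm:strata}?
\end{question}

\paragraph{Related results in the literature.}
The closest earlier work is that of Boissy--Lanneau. They proved that $\lambda(f)>\sqrt2$ in the hyperelliptic components of orientable strata \cite{BL1}, and later found the exact minimum there \cite{BL2}. They also gave examples with two singularities, in odd genus, whose dilatations tend to $1$ \cite{BL1}. We know of no published lower bound for minimal strata that grows faster than Penner's.

Producing small dilatations by varying the cross section is an idea of McMullen \cite{Mc}, developed by Hironaka \cite{Hi}, Agol--Leininger--Margalit \cite{ALM} and Yazdi \cite{Ya}, among others. Our use of Jacobsthal's function follows \cite{Ya}. The triangulations in \S\ref{sec:lower} are those of Agol \cite{Ag}, as constructed by Gu\'eritaud \cite{Gu}, and the matrix used there is an integral form of the face relations of Landry--Minsky--Taylor \cite{LMT}. In \S\ref{sec:guests} we use the correspondence between squared rectangles and electrical networks \cite{BSST}.

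\section{Minimal strata}\label{sec:lower}

In this section $f$ has a single singularity, with $p=4g-2$ prongs. We give the surface the flat metric in which $f$ is affine with diagonal derivative.

\subsection{An invariant of saddle connections}

The directions at the singularity form a circle of length $p\pi$. We identify it with $\R/p\Z$, measuring angles counterclockwise in units of $\pi$. For an oriented saddle connection $e$, let $\vartheta(e)$ be its initial direction, and let $\bar e$ be its reverse. The two ends of $e$ are parallel, so we may define
\[ \Delta(e)=\vartheta(\bar e)-\vartheta(e)\in\Z/p\Z. \]

\begin{lemma}\label{lem:Delta}
We have $\Delta(\bar e)=-\Delta(e)$ and $\Delta(f(e))=\Delta(e)$. If $e_1,e_2,e_3$ bound a euclidean triangle counterclockwise, then $\sum\Delta(e_i)=1$.
\end{lemma}

\begin{proof}
The first identity is clear. The second holds because the action of $f$ on directions commutes with rotation by $\pi$. The angles of the triangle are the differences $\vartheta(\bar e_i)-\vartheta(e_{i+1})$, and they add up to $1$.
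\end{proof}

\subsection{Lifetimes}

We pass to a translation surface $X$ with an affine map $\hat f$ whose derivative is diagonal with positive entries. If the foliations are orientable, take $\hat f=f^2$. Otherwise take a suitable lift of $f$ to the orientation double cover, and pull $\Delta$ back. Let $\chi$ be the Euler characteristic of $X$ minus its singularities, and put $P=\lambda(\hat f)^{|\chi|}$. In both cases
\begin{equation}\label{eq:P} P=\lambda(f)^{p}. \end{equation}

An \emph{empty rectangle} is an immersed rectangle with horizontal and vertical sides and no singularity in its interior. For $t\in\R$, consider the saddle connections that are chords of an empty rectangle whose width is $e^{2t}$ times its height. By \cite[\S2]{Gu}, for all $t$ outside a discrete set they form a triangulation $\cT_t$ of $X$, each triangle of which lies in an empty rectangle. It has $3|\chi|$ edges. By \emph{edges} and \emph{faces} we mean those of all the $\cT_t$. Their $\hat f$-orbits are the edges and faces of the veering triangulation of the punctured mapping torus. This has as many edges as tetrahedra, and Tsang \cite{Ts} proved that it has at most $P^2/2$ tetrahedra.

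The \emph{lifetime} $\mu(e)$ of an edge is the measure of $\{t:e\in\cT_t\}$. Write $|e|$ for the width of $e$, that is, its horizontal extent. Each face has a \emph{wide} side $w$ and two \emph{narrow} sides $s,s'$, with $|w|=|s|+|s'|$.

\begin{lemma}\label{lem:life}
The lifetimes, summed over the orbits of edges, add up to $3\log P$. In each face, $\mu(s)\geq\frac12\log(|w|/|s|)$.
\end{lemma}

\begin{proof}
The map $\hat f$ shifts the parameter $t$ by $h=\log\lambda(\hat f)$. So the sum is the integral of the number of edges of $\cT_t$ over $[0,h]$, which is $3|\chi|h$.

The bounding box of a face is empty. Start with the rectangle having $s$ as a diagonal, and widen it inside this box, keeping its height. Its width runs from $|s|$ to $|w|$, and $s$ remains a chord throughout.
\end{proof}

Orient all edges from left to right. Let $A$ be the integer matrix with a column for each orbit of edges and a row $w-s-s'$ for each orbit of faces.

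\begin{proposition}\label{prop:minors}
Every minor of $A$ has absolute value at most $P^{18}$.
\end{proposition}

\begin{proof}
Fix a nonzero minor. A \emph{matching} chooses one side of each face of the minor, in such a way that each column of the minor is chosen exactly once. The minor is a signed count of matchings. Define the mass of a matching to be the product of the ratios $|\mbox{chosen side}|/|w|$. The chosen sides lie in distinct orbits, so by Lemma~\ref{lem:life} each matching has mass at least $P^{-6}$. It suffices to bound the total mass by $P^{12}$.

Form a random graph on the orbits of edges. Independently for each face of the minor, choose a narrow side $s$ with probability $|s|/|w|$, and link $w$ to $s$. Call a matching \emph{compatible} if it always chooses an end of the link. This happens with probability equal to its mass. So the total mass is the expected number of compatible matchings.

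A compatible matching is an orientation of the links with prescribed indegrees, each $0$ or $1$. Its directed cycles are therefore disjoint, and every other compatible matching is obtained by reversing some of them. Hence there are at most $2^c$ compatible matchings, where $c$ is the largest number of disjoint cycles in the graph.

Call an orbit \emph{durable} if its lifetime is at least $\frac12\log2$. By Lemma~\ref{lem:life}, there are $D\leq6\log_2P$ durable orbits, and every face has a durable narrow side. At most $D$ disjoint cycles pass through durable orbits. Along any other cycle, the third side of each face is durable. A signed sum of the rows along that cycle then telescopes to a vector supported on the durable columns. The rows of a nonzero minor are linearly independent, so disjoint cycles give independent vectors. There are thus at most $D$ such cycles. We conclude that $2^c\leq2^{2D}\leq P^{12}$.
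\end{proof}

\subsection{Proof of the lower bound}

For a face $\Phi$, let $\epsilon(\Phi)=\pm1$ be the sign for which $\epsilon(\Phi)(w-s-s')$ is the counterclockwise boundary. Extend $\epsilon$ linearly to row vectors. If $z$ is an integer vector with $zA=0$, then applying $\Delta$ and Lemma~\ref{lem:Delta} shows that $p$ divides $\epsilon(z)$.

The sum of the triangles of one $\cT_t$, with signs $\epsilon$, gives a vector $z$ with $zA=0$ and $\epsilon(z)>0$. By Cramer's rule, the left kernel of $A$ is spanned over $\mathbb{Q}$ by vectors with at most $\operatorname{rank}(A)+1\leq P^2$ nonzero entries, each of which is a minor up to sign. One of these has $\epsilon(z)\neq0$. Proposition~\ref{prop:minors} now gives
\[ p\leq|\epsilon(z)|\leq P^{20}. \]
By \eqref{eq:P} we have $\log\lambda(f)\geq(\log p)/(20p)$, which implies the lower bound of Theorem~\ref{thm:minimal}.

\section{Labelled square-tiled surfaces}\label{sec:labels}

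We now set up the construction behind all of our upper bounds.

\subsection{A cohomology class}

Let $F$ be a closed connected oriented surface glued from $Q$ squares by translations and half-turns. Its \emph{rows} and \emph{columns} are the horizontal and vertical annuli one square thick. Assume that some row has at least five squares.

Following Thurston \cite{Th}, rescale the rows and columns so that they all have the same modulus. The products $T_A$ and $T_B$ of the Dehn twists in all rows and in all columns are then affine, with derivatives
\[ \begin{pmatrix}1&c\\0&1\end{pmatrix}\quad\mbox{and}\quad\begin{pmatrix}1&0\\-c&1\end{pmatrix},\qquad c>2. \]
They fix the horizontal and the vertical edges, respectively. The map $\phi=T_BT_A$ is pseudo-Anosov relative to the vertices. Its eigenvalues are negative and its eigendirections have negative slope. Thus each NW or SE corner of a square contains one unstable prong. The map $T_A$ reverses the horizontal component of this prong and moves it one corner clockwise, and $T_B$ moves it one corner further.

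A \emph{labelling} consists of integers $t(s)$ and $\theta(s)$ for each square $s$, and a choice of rows and columns called \emph{steps}. A step row has a marked vertical edge $\rho$, its \emph{rung}, and a positive integer \emph{height}. The arcs $\rho$ and $T_A^{-1}\rho$ cut the row into two triangles, one along each boundary circle. One of them is declared \emph{high}. Let $u$ be the function equal to the height on each high triangle, and to $0$ elsewhere. Step columns and a function $v$ are defined in the same way, using horizontal rungs and $T_B$. We require that:
\begin{itemize}
\item $t+u$ is continuous across horizontal edges, and $t+v$ across vertical edges;
\item each vertex has a horizontal edge that is not a rung.
\end{itemize}

Put $\bar\theta=t-\theta$ and
\[ U=\bar\theta+u+(\theta+v)\circ T_A. \]
The \emph{weight} of a NW or SE corner is the value of $\bar\theta+u$ on its prong. The weight of a NE or SW corner is the value of $\theta+v$ on the $T_A$-image of a prong. The \emph{weight} $a_x$ of a vertex $x$ is the sum of the weights of its corners. Its \emph{level} $t_x$ is the value of $t+u+v$ near $x$, beside a horizontal edge that is not a rung.

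Let $M$ be the mapping torus of $\phi$, with the vertex orbits blown up to boundary tori.

\begin{lemma}\label{lem:class}
There is a class $\xi\in H^1(M;\Z)$ whose value on a closed orbit is the sum of $U$ along the corresponding orbit of $\phi$. The torus at $x$ has a homology basis $\beta,\omega$, where $\beta$ is the orbit of all the unstable prongs, such that $\xi(\beta)=a_x$ and $\xi(\omega)=t_x$.
\end{lemma}

If an orbit meets a discontinuity of $U$, we traverse it twice and push it off along the unstable direction.

\begin{proof}
Regard functions as $2$-chains. Split $\partial t=V_t+H_t$ and $\partial\theta=V_\theta+H_\theta$ into vertical and horizontal parts. The continuity conditions say that
\[ \partial u=-H_t+(1-T_A^{-1})R,\qquad \partial v=-V_t+(1-T_B^{-1})R', \]
where $R$ and $R'$ are the sums of the vertical and horizontal rungs, with coefficients $\pm$ their heights. Since $T_A$ fixes horizontal chains and $T_B$ fixes vertical chains, we get
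\[ \partial U=(\phi^{-1}-1)\eta,\qquad \eta=V_\theta-V_t-R-R'. \]
So $U$, together with the flow strips from $\phi^{-1}\eta$ to $\eta$, is a relative $2$-cycle. Let $\xi$ be its dual. The value on closed orbits, including $\beta$, follows.

Choose a horizontal edge $e$ at $x$ that is not a rung, and a direction $z$ just counterclockwise of $e$. Then $\phi(z)$ lies in the corner clockwise of $e$. Let $\omega$ follow the flow from $z$ to $\phi(z)$ and return across $e$. As $e$ does not occur in $\eta$, we have $\xi(\omega)=U(z)=t_x$. If $x$ has $2n$ corners, then $\beta-n\omega$ is the circle of directions at $x$. Hence $\beta,\omega$ is a basis.
\end{proof}

\subsection{Cross sections}

We use the following theorem of Fried; see \cite{Fr} and \cite[Expos\'e 14]{FLP}. A primitive class in $H^1(M;\Z)$ that is positive on all closed orbits is dual to a connected cross section. After the boundary circles are collapsed to points, the first return map is pseudo-Anosov, and its foliations are the traces of the suspended foliations.

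A \emph{horizontal move} from $s$ to $s'$ is a component of $s\cap T_A^{-1}(s')$, where squares are taken to be open. Its \emph{cost} is $\frac12(\bar\theta(s)+\theta(s'))+u$. A \emph{vertical move} from $s$ to $s'$ is a component of $s\cap T_B^{-1}(s')$, and its cost is $\frac12(\theta(s)+\bar\theta(s'))+v$. There are at most $4Q^2$ moves. A closed orbit makes horizontal and vertical moves alternately, and its total cost is its $\xi$-value.

\begin{proposition}\label{prop:section}
Suppose that $\xi$ is primitive and that all vertices have positive weight. Let $\tau_0\geq1$. Suppose that every move costs at least $\tau_0/30$, apart from some \emph{cheap} moves. Suppose that these form disjoint cycles of length four, have nonnegative costs, and cost at least $1$ in total around each cycle.

Then $\xi$ is dual to a cross section whose first return map $f$ satisfies
\[ \log\lambda(f)\leq 60\log(33Q^2\tau_0)/\tau_0. \]
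Each vertex $x$ gives $m=\gcd(a_x,t_x)$ points with $a_x/m$ prongs each, and $f$ has no other singularities.
\end{proposition}

\begin{proof}
The hypotheses make $\xi$ positive on closed orbits, so Fried's theorem applies. By Lemma~\ref{lem:class}, the cross section has $m$ boundary circles on the torus at $x$. They are permuted transitively and carry $a_x$ prongs in all.

A periodic sequence of moves determines at most one orbit, since $\phi$ is affine and hyperbolic along it. With finitely many exceptions, such a sequence splits into words consisting of one move that is not cheap, followed by $k\geq0$ cheap moves. A word is determined by its first move and $k$. For $h=30\log(33Q^2\tau_0)/\tau_0$, the sum of $e^{-h\cdot\mathrm{cost}}$ over all words is at most
\[ 4Q^2e^{-h\tau_0/30}\sum_{k\geq0}e^{-h\lfloor k/4\rfloor}\leq32Q^2\tau_0\,e^{-h\tau_0/30}<1. \]
Traversing each closed orbit $\gamma$ twice, we find that $\sum_\gamma e^{-2h\xi(\gamma)}$ converges. Since $\log\lambda(f)$ is the growth rate of the periodic orbits of $f$, it is at most $2h$.
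\end{proof}

Suppose that $t$ is odd and that $u,v$ are even. An orientation of the four sides of a square is \emph{admissible} if opposite sides point the same way, and the source is a NE or SW corner exactly when $\theta$ is even. Each square has two admissible orientations. Call $F$ \emph{coherent} if its edges can be oriented admissibly in all squares at once.

\begin{lemma}\label{lem:orient}
Suppose that $t$ is odd, $u$ and $v$ are even, and some vertex has four corners. Then the foliations of $f$ are orientable if and only if $F$ is coherent.
\end{lemma}

\begin{proof}
Let $w\in H^1(M;\Z/2\Z)$ be the obstruction to orienting the unstable direction. It is nonzero on the loop $\omega$ at a vertex with four corners. So it vanishes on the cross section if and only if $w\equiv\xi$.

Choose an admissible orientation in each square, and orient the unstable direction there like the horizontal sides. Modulo $2$, this orientation jumps along $\eta\equiv V_\theta$ and along the edges where the choices disagree. Hence $w\equiv\xi$ on $F$ if and only if $F$ is coherent. If the choices agree everywhere, then $T_B$ preserves the orientation, while $T_A$ reverses it exactly where $1+\theta+\theta\circ T_A\equiv U$ is odd. In that case $w$ is dual to the cycle defining $\xi$, reduced modulo $2$.
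\end{proof}

\subsection{Examples with one singularity}

We complete the proof of Theorem~\ref{thm:minimal}. Let $F$ be a torus with one column of $g$ squares. Give its horizontal circles the levels $t_i=g+i$, for $0\leq i<g$. Each row is a step, with $\theta=0$, with $t$ the smaller of the two adjacent levels, and with height their difference. There are no step columns. Thus the construction of $\xi$ applies equally to $\phi=T_B^{-1}T_A$, which is a linear Anosov map of trace $g+2$.

This map fixes both unstable prongs at each vertex. They lie in NE and SW corners, so at the $i$th vertex the orbit of either one has $\xi$-value $t_i$. Up to sign, the value of $\xi$ on the circle of directions is the coefficient of the vertex in $\partial\eta$, namely
\[ b_i=t_{i-1}-2t_i+t_{i+1}\qquad(\mbox{indices modulo }g). \]
So the vertex gives $m_i=\gcd(t_i,b_i)$ points with $2t_i/m_i$ prongs each. We have $b_0=g$, $b_{g-1}=-g$, and $b_i=0$ otherwise. Hence there is exactly one singularity, and it has $2t_{g-1}=4g-2$ prongs.

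The class $\xi$ is primitive, and $U\geq g$ everywhere. Fried's theorem therefore gives a map $f$ with $\log\lambda(f)\leq\log\lambda(\phi)/g<\log(g+2)/g$. Its foliations are orientable, because $\phi$ preserves orientations of its own foliations.

\section{Prescribing the singularities}\label{sec:pieces}

By Proposition~\ref{prop:section}, our task is to build labelled surfaces with prescribed weights and levels. We first make pieces containing the required vertices, along with some unwanted ones. We then glue the pieces so that the unwanted vertices cancel.

Fix a large $N$, put $\Lambda=\log N$, and let $\tau$ be an odd integer with $\Lambda^4\leq\tau\leq N$. All constants are absolute. In the \emph{even case}, when all prescribed weights are even, every label change and step height below can and will be taken even. The pieces are then coherent.

\subsection{Pieces}

A \emph{plain} square has $t=\tau$ and $\theta=\theta_0$, a fixed even integer within $1$ of $\tau/2$. The \emph{charge} of a vertex is $a_x-2t_x$. Vertices of charge $0$ give no singularities.

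To \emph{bend} a rectangle by $\gamma$ at one of its corners is to add $\pm\gamma$ to $\theta$ throughout it, so that the weight of that corner rises by $\gamma$. This adds $\gamma$ to the charge at that corner and at the opposite one, adds $-\gamma$ at the other two, and changes no other charge.

A \emph{defect} is a vertex of level $\tau$, with charge at most $0.6\tau$ in absolute value, that has a \emph{whisker}. A whisker is a straight path of two edges starting at the vertex, lying at level $\tau$, and crossed by no step. Its far end must have charge $0$, and the corners on each side of its middle vertex must have total weight $\tau$. Whiskers are always disjoint. The \emph{charge of a piece} is the total charge of its defects.

\medskip\noindent\textbf{Residents.}
A resident is a vertex of level $\tau$ with prescribed weight $a>\tau$. If $a$ is not divisible by $\tau$, we make a piece for it as follows.

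If $a<3\tau$, take a vertex of a plain $100\times100$ torus, and put $b=a-2\tau$. Otherwise take the cone point of a plain genus two translation surface with three squares, each subdivided into $100\times100$. In this case choose $b\equiv a-6\tau\pmod{4\tau}$ with $-3\tau\leq b<\tau$.

Bend the $10\times10$ blocks at the vertex, one in each of its $4$ or $12$ corners, by nearly equal amounts with sum $b$. The other corners of these blocks are defects, with whiskers pointing away from the vertex. The piece has charge $-b$. The weight of the vertex is less than $7\tau$, and falls short of $a$ by a nonnegative multiple of $4\tau$.

\medskip\noindent\textbf{Pillows.}
Double a plain $100\times100$ square along its boundary, giving mirror corners equal weights. The four corner vertices have weight within $2$ of $\tau$. At each of them, bend the front and back $10\times10$ blocks by about $\tau/4$. All corners of these blocks are then defects, and those on the folds have whiskers along the folds. The piece has charge $-4\tau$.

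\medskip\noindent\textbf{Ramps.}
Consider a rectangular torus with constant $\theta$. Suppose that the vertex $(j,i)$ is to have level $\tau+Y_i-X_j$, for given cyclic sequences $X$ and $Y$. Let $t(s)$ be the least level of a corner of $s$. Make a step of each row or column across which the level changes, with the change as its height. The continuity conditions then hold.

A prong at the boundary of a step lies in the triangle along that boundary. The exception is at an end of the rung, where it lies in the other triangle. This gives the following rule.
\begin{center}
\emph{A rung of height $\alpha$ adds $\alpha$ to the charge of its lower end\\ and $-\alpha$ to that of its higher end.}
\end{center}
Here lower and higher refer to the level, and there are no other charges.

For odd $\tau\leq\tau'$, take such a torus of width $100$, with $X=0$ and $\theta=\theta_0$. Let the level stay at $\tau$ for $100$ rows, climb to $\tau'$ in steps of $2$, stay there for $100$ rows, and descend in steps of $2$. Put the rungs on one vertical line. This \emph{ramp} has two defects of charge $2$ at level $\tau$, and two of charge $-2$ at level $\tau'$, with vertical whiskers. If $\tau=\tau'$, we take four defects of charge $0$ instead.

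\medskip
In all of these pieces, $\theta$ and $\bar\theta$ are at least one seventh of the least level in the piece.

\subsection{Guests}\label{sec:guests}

A vertex of small weight forces some moves to be cheap, and its level may have to differ from $\tau$ to give the right greatest common divisor. The next piece handles both problems. Put $K=C_1\Lambda$ for a large constant $C_1$.

\begin{lemma}\label{lem:guest}
Let $0<a\leq\tau$, and let $\delta$ be a multiple of $4$ in $[\tau/2K,\tau/K]$. There is a labelled torus with $O(K\tau)$ squares and the following properties.
\begin{enumerate}
\item One vertex $x$, the \emph{guest}, has weight $a$ and level $\tau+\delta$. There are $O(K)$ defects, of total charge $I=2\tau+2\delta-a$. All other vertices have charge $0$.
\item The two rows and two columns at $x$ are steps. Except on the four squares at $x$, both $\theta$ and $\bar\theta$ are at least $\tau/5$.
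\item Every move costs at least $\tau/30$, except for a cycle of four moves around $x$. These have nonnegative costs with sum $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $I=8k\delta+4J+c$, with $c\in\{7,8,9,10\}$ and $\delta\leq4J<9\delta$. Then $1\leq k\leq K$.

Kenyon \cite{Ke} proved that an integer rectangle with sides $m\leq n$ can be tiled by $n/m+O(1+\log m)$ integer squares. So a rectangle of width $2J$ and height $\delta$ can be tiled by $O(\Lambda)$ squares with even sides. Let $Z\subset[0,\delta]$ be the set of heights of their horizontal sides. Each square joins two elements of $Z$, and the resulting multigraph is connected. Choose a closed walk from $0$ that traverses each of its edges twice.

\medskip\noindent\emph{The levels.}
We define sequences $X$ and $Y$ as for ramps, with $x=(0,0)$. Put $X_0=0$. On each side of $j=0$, let $X$ make $2k$ \emph{big} jumps between $0$ and $\delta$, starting at once. On the rest of the circle, let $X$ follow the closed walk, with one jump for each edge. Between consecutive jumps, except at $j=0$, insert a \emph{plateau} of ten columns on which $X$ is constant.

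Put $Y_0=\delta$, and let $Y$ make $2k$ big jumps on each side of $i=0$ in the same way. On the rest of the circle, $Y$ crosses $[0,\delta]$ four times. The first crossing has slope $2$, with a plateau at each element of $Z$. The others have constant slopes in $\{1,2,4\}$, with plateaus at their ends. Choose the four slopes to have sum $c$, all even if $c$ is even.

The \emph{end lines} are the two axes and the lines bounding plateaus. Every crossing of end lines at level $\tau$ has a whisker pointing into a plateau: a vertical one if the crossing is on $j=0$, and a horizontal one otherwise. This remains true as long as rungs end on, and bent rectangles are bounded by, vertical and horizontal end lines, apart from the rungs stacked on $j=1$ below. Start with $\theta=\theta_0$.

\medskip\noindent\emph{The big steps.}
On each side of $x$, put the rungs of $k$ big step columns on the line $i=1$, and those of the other $k$ on $i=-1$. Use different lines for the two columns at $x$. As $Y_{\pm1}=0$, each such rung has its higher end at level $\tau$. Its lower end has charge $\delta$. Cancel that charge by bending, by $-\delta$, the rectangle of height one spanned by this end and $x$. The other two corners of the rectangle have level $\tau$. Treat the big step rows in the same way, using the lines $j=\pm1$.

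This lowers the weight of each corner at $x$ by $2k\delta$. Outside the four squares at $x$, it changes $\theta$ by at most $k\delta\leq\tau/4+\delta$. Apart from $x$, it leaves charges only at crossings of level $\tau$, each at most $2k\delta+O(\delta)$ in absolute value.

\medskip\noindent\emph{The other steps.}
Put their rungs on $j=1$ or $i=1$. Along a stretch of constant slope the charges telescope. What remains is a distribution $b^0$ of charge on crossings of end lines, of total variation $O(\delta\Lambda)$. We claim that there is a distribution $b^1$, also of total variation $O(\delta\Lambda)$, with the same sum as $b^0$ on every line, with value $-(4J+c)$ at $x$, and otherwise supported on $O(\Lambda)$ crossings of level $\tau$.

Think of each of these steps as carrying a current equal to its height, upward across the interval of $[0,\delta]$ that it spans. The total current across each generic point of $[0,\delta]$ is $4J+c$. For $z\in Z$, take the sum of $b^0$ over the horizontal end lines with $Y=z$, and subtract its sum over the vertical end lines with $X=z$. By the rule for rungs, the difference is the net current leaving $z$. It is $4J+c$ for $z=0$, it is $-(4J+c)$ for $z=\delta$, and it is $0$ otherwise.

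Once the prescribed value at $x$ is subtracted from the two axes, all these differences vanish. For each $z$ there are end lines of both kinds, and they cross at level $\tau$. The required sums can therefore be realized on the crossings that lie on one chosen line of each kind. This proves the claim.

As $b^1-b^0$ sums to zero on every line, it is produced by bending the rectangles spanned by $x$ and the points of its support. This changes $\theta$ by $O(\delta\Lambda)$. The weight of $x$ is now $2\tau+2\delta-I=a$. The charges on the torus sum to zero, so the defects have total charge $I$.

\medskip\noindent\emph{The moves.}
Each corner at $x$ has weight $a/4+O(\delta\Lambda)$. Adding a constant to $\theta$ on a row or column at $x$ changes no charge, and transfers weight between two of these corners. With constants of size $O(\delta\Lambda)$, we make all four weights nonnegative.

Take $C_1$ so large that all the terms $O(\delta\Lambda)$ are at most $\tau/100$. Then (1) and (2) hold. Each corner weight at $x$ is $\delta$ plus one of the labels $\theta,\bar\theta$ of its square. That label is thus at least $-\delta$, and the other one is at least $\tau/2$. Each of the four moves made by the prongs at $x$ costs the average of two corner weights at $x$. Every other move involves a label that is at least $\tau/5$, and so costs at least $(\tau/5-\delta)/2$. This gives (3).
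\end{proof}

\subsection{Cancelling the defects}

\begin{lemma}\label{lem:cancel}
There is a constant $C_2$ with the following property. Take a list of residents of level $\tau$, in which each weight divisible by $\tau$ is at least $3\tau$ and occurs a multiple of four times. Take the pieces for the other residents, together with some pillows, ramps and guests. Suppose that the $q\geq1$ defects in question, at level $\tau$, have total charge $0$, and that the residents have total weight $W\geq C_2\tau q$.

Then we can add $O(W)$ squares with $\theta,\bar\theta\geq\tau/7$, and reglue along edges crossed by no step, with the following result. The pieces are connected to each other, these defects are gone, each resident appears with its prescribed weight, and every other new vertex has charge $0$. In the even case, the regluing can be made either coherently or incoherently.
\end{lemma}

\begin{proof}
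We first pair up the defects, and then hide the pairs inside residents.

\medskip\noindent\emph{Pairing.}
A \emph{socket} at a vertex is a straight path of two edges centered there, whose ends have charge $0$, such that the corners on one side of the vertex have total weight $\tau$. A \emph{pair} consists of two vertices with opposite charges, one with a whisker and the other with a parallel socket.

For each defect $y$, take a new plain $100\times100$ torus with a center $y'$, and a socket at $y'$ parallel to the whisker of $y$. Split the negative of the charge of $y$ nearly equally between the two corners on one side of this socket. In all we get $2q$ corners with demands $\gamma_i$, where $|\gamma_i|\leq\tau/3$ and $\sum\gamma_i=0$. Order them so that the partial sums $\sigma_i$ satisfy $|\sigma_i|\leq\tau/3$.

At the $i$th corner, bend a larger square block by $\sigma_i$ and a smaller one by $-\sigma_{i-1}$. Use the sizes $10,20,30,40$ for the four blocks in each torus. Labels change by at most $\tau/3$, and $(y,y')$ becomes a pair.

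The three outer corners of the larger $i$th block pair off with the corresponding corners of the smaller $(i+1)$st block. For corners on an axis through a center, the whiskers and sockets lie along that axis; for the others they are vertical. We now have $n<7q$ pairs, and they link all the pieces together.

\medskip\noindent\emph{Three operations.}
To \emph{cross-glue} two parallel oriented edges is to slit them and glue the left side of each to the right side of the other. This identifies the tails and identifies the heads. When distinct vertices are identified, their weights add.

A \emph{join} turns a pair $(y,y')$ into vertices of weight $p\tau$, for any chosen $p\geq3$. Cross-gluing the first edge of the whisker with an edge of the socket, so that $y$ meets $y'$, gives two adjacent vertices of weight $4\tau$. Alternatively, slit the whisker and the socket, and glue the two resulting circles of four edges so that $y$ meets the charged side of $y'$. This gives a cycle of four vertices of weight $3\tau$. Next, cross-gluing an edge that has distinct ends with such an edge of a new plain torus adds $2\tau$ at both ends. Repeating this, we get two vertices of weight $p\tau$ if $p$ is even, and four if $p$ is odd. Joining an uncharged part of the surface to a new plain torus creates such vertices without using up a pair.

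A \emph{raise} adds $4\tau$ to the weight of a resident. For the first raise, take an edge from the resident to an unused vertex of weight $2\tau$, and cross-glue it with an edge of a plain one-square torus. The resident now carries horizontal and vertical loop edges. For later raises, cross-glue one of these loops with a non-loop edge of a new plain torus.

A resident with loops can also \emph{absorb} a pair. Cross-glue a loop with the first edge of the whisker, and then a loop with an edge of the socket. The charges cancel, the loops persist, and the weight increases by $8\tau$.

\medskip\noindent\emph{Case 1. Some weight $p\tau$ occurs at least $4n$ times.}
Join all the pairs, producing vertices of this weight. Create the remaining residents of weight divisible by $\tau$ by further joins. Raise the other residents to their prescribed weights.

\medskip\noindent\emph{Case 2. No such weight occurs $4n$ times.}
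The residents of weight at most $100\tau$ then have total weight at most $100\tau(q+400n)$. This is at most $W/2$ if $C_2$ is large.

Create the residents of weight divisible by $\tau$ by joins, with initial weights in $\{3\tau,\dots,6\tau\}$ that are correct modulo $4\tau$. Now every resident is present with weight less than $7\tau$. One with prescribed weight $a>100\tau$ can be raised once and then absorb at least $a/10\tau$ pairs without exceeding $a$. Since $W/20\tau\geq n$, all the pairs can be absorbed. Finish by raising.

\medskip
In the even case, only cross-gluings are used. Each can be made to respect the orientations of the edges; in a join, this determines which edge of the socket to use. The result is coherent. Consecutive blocks are linked by three pairs, so the cross-gluings of any one such pair are not needed for connectivity. Making one of them with opposed orientations gives an incoherent result with the same weights.
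\end{proof}

\section{Arbitrary strata}

\subsection{Proof of the upper bound}

It is convenient to allow a few marked points with one prong.

\begin{proposition}\label{prop:main}
Consider a list of integers $p$, each at least $3$ except for at most seven $1$s, with $\sum(p-2)\equiv0\pmod4$. Suppose that it has $d$ distinct values and that its sum $N$ is large. Then there is a pseudo-Anosov map with exactly these singularities and
\[ \log\lambda\leq Cd\,(\log N)^{15}/N. \]
If every $p$ is even, the foliations can be made either orientable or nonorientable.
\end{proposition}

\begin{proof}
Let $C_0$ be a large constant, to be fixed in Step 4. The \emph{size} of a sublist is its sum.

\medskip\noindent\emph{Step 1. Blocks and levels.}
For each value $p$, put the largest possible multiple of four of its occurrences into one \emph{block}. Any four integers contain a nonempty subset with sum $0$ modulo $4$. So the remaining entries split into blocks of at most four entries, each with $\sum(p-2)\equiv0\pmod 4$. There are at most $4d$ blocks, each with at most four distinct values.

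A block has at most $4\Lambda/\log\Lambda$ prime divisors greater than $\Lambda$. By the prime number theorem, some prime $\ell\in[20\Lambda,40\Lambda]$ divides none of its entries. Put
\[ w=N/(640\,C_0\,d\Lambda^7). \]
Call a block \emph{light} if its size is less than $w$. To each other block $B$, of size $W_B$, we assign a level $\tau=\ell^k$ and $n_B$ light blocks, each of size at most $\tau$, so that
\begin{equation}\label{eq:room}
W_B\geq C_0\,\tau\Lambda^4(\Lambda^2+n_B).
\end{equation}

If $W_B<80C_0w\Lambda^7$, take $n_B=0$, and let $\tau$ be the largest power of $\ell$ not exceeding $w/(C_0\Lambda^6)$. Otherwise take $\tau\in[w,40\Lambda w)$. Then \eqref{eq:room} permits any $n_B\leq W_B/(80C_0w\Lambda^5)$. Blocks of this second kind have total size at least $N/2$, so they have room for at least $2d\Lambda^2$ light blocks, which is enough.

The least level satisfies
\begin{equation}\label{eq:tau}
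\tau_0\geq w/(40C_0\Lambda^7).
\end{equation}
As $d\leq\sqrt{2N}$, this exceeds $\Lambda^4$ for large $N$. We now treat each $B$ separately, along with its light blocks.

\medskip\noindent\emph{Step 2. Residents and guests.}
If $p$ occurs $4\tau j+r$ times in $B$, with $r<4\tau$, take $4j$ residents of weight $p\tau$. Write $r$ as a sum of at most $4\ell k=O(\Lambda^2)$ powers $\ell^i$ with $i<k$. If $\ell^ip>\tau$, take a resident of weight $\ell^ip$. Since $\ell\nmid p$, it accounts for $\ell^i$ singularities with $p$ prongs.

The other terms, and the light blocks, make up $O(\Lambda^2+n_B)$ \emph{lots}. Each lot consists of equal entries $p$ and has size at most $\tau$. Split it into $O(\Lambda^3)$ parts, each with an odd number $m\leq\varepsilon\tau/\Lambda^3$ of entries, where $\varepsilon$ is a small constant.

For each part we want a level $m\nu=\tau+\delta$, with $\delta$ as in Lemma~\ref{lem:guest} and $\nu$ prime to $p$. The values of $\nu$ giving such a $\delta$ are odd, and form a progression of difference $4$ with at least $\tau/9Km$ terms. Iwaniec \cite{Iw} proved that any $O(\log^2 p)$ consecutive integers contain one prime to $p$. Applied to the odd part of $p$, this gives the same for our progression. So a suitable $\nu$ exists if $\varepsilon$ is small. The guest of weight $mp$ and level $m\nu$ accounts for the part.

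\medskip\noindent\emph{Step 3. Balancing the charge.}
Arrange the blocks that are not light in a chain, with a ramp between consecutive ones. The ramps contribute charge $0$, $\pm4$ or $\pm8$ to $B$. A resident piece or guest accounting for $m$ singularities with $p$ prongs has charge congruent to $-m(p-2)$ modulo $4$, because $m$ and the levels are odd. So the total charge at $B$ is divisible by $4$.

Each of the $O(\Lambda^2)$ resident pieces has charge greater than $-\tau$, and each guest has charge greater than $\tau$. Add $O(\Lambda^2)$ further guests of weight $2$, at least $10K$ of them, so that the total is positive. They give no singularities. Their charges $2\tau+2\delta-2$ are divisible by $4$. As their parameters $\delta$ vary, the total runs through at least $\tau$ consecutive terms of a progression of difference $8$. We may thus make it a positive multiple of $4\tau$, and then make it zero by adding pillows. The number of pillows is at most a constant times the number of other pieces.

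\medskip\noindent\emph{Step 4. Conclusion.}
There are $q=O(\Lambda^4(\Lambda^2+n_B))$ defects at $B$, and its residents have total weight $W_B-O(\tau\Lambda^2)$. The implied constants do not depend on $C_0$. For large $C_0$, the inequality \eqref{eq:room} therefore gives the hypothesis of Lemma~\ref{lem:cancel}. Apply that lemma at each $B$. We obtain a connected labelled surface with $Q\leq N^{O(1)}$ squares.

The class $\xi$ is primitive, since it takes the value $2$ and an odd value. No step has been cut, so the moves along the rows and columns at a guest are those of Lemma~\ref{lem:guest}. All other moves involve only squares with $\theta,\bar\theta\geq\tau_0/7$. Proposition~\ref{prop:section} now gives a map with the required singularities and $\log\lambda=O(\Lambda/\tau_0)$. By \eqref{eq:tau} this is $O(d\Lambda^{15}/N)$. The statement on orientability follows from Lemmas~\ref{lem:orient} and~\ref{lem:cancel}.
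\end{proof}

We deduce the upper bound of Theorem~\ref{thm:strata}. Every component of a stratum contains pseudo-Anosov maps, so bounded $g$ only affects the constant. For a stratum of large genus we have $4g-4\leq N\leq12g$, and Proposition~\ref{prop:main} applies directly.

It remains to treat the components of orientable strata. For large $g$ our dilatations are less than $\sqrt2$, so by \cite{BL1} our maps do not lie in hyperelliptic components. By Kontsevich--Zorich \cite{KZ}, an orientable stratum of genus at least $4$ has just one non-hyperelliptic component, unless all zeros of the abelian differential have even orders $2k_1,\dots,2k_r$. In that case there are two, distinguished by spin parity.

Apply Proposition~\ref{prop:main} to the list $2k_1+1,\dots,2k_r+1$, augmented by $j$ entries equal to $1$. Two values of $j\in\{0,\dots,7\}$, differing by $4$, satisfy the congruence. For each of them, lift the resulting map to the orientation double cover. The lift has the same dilatation, and lies in the given stratum.

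Lanneau \cite[Theorem 4.2]{La} computed the spin parity of such a cover. It is $|n_+-n_-|/4$ modulo $2$, where $n_\pm$ counts the singularities downstairs with $p-2\equiv\pm1\pmod4$. The two values of $j$ thus give the two parities.

\subsection{Proof of the lower bound}

Let $f$ belong to $\cS$, and puncture the surface at the singularities. The result has $|\chi|\leq6g-6$, and its mapping torus has at least $d(\cS)$ cusps. Adams \cite{Ad} proved that a hyperbolic $3$-manifold with $n$ cusps has volume at least $nv_3$, where $v_3>1$ is the volume of the regular ideal tetrahedron. Kojima--McShane \cite{KM} proved that the volume of the mapping torus is at most $3\pi|\chi|\log\lambda(f)$. Hence $\log\lambda(f)\geq d(\cS)/(18\pi g)$. As $18\pi<57$, this completes the proof of Theorem~\ref{thm:strata}.

\end{document}
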